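# Level seven suffices: hyperbolicity of Siegel modular varieties in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Satake compactification of $\mathcal A_g(n)$ is Kobayashi hyperbolic, and has only subvarieties of general type, exactly when $n\ge7$. The best previous sufficient condition was $n>6g$. We also show that a full level structure on a non-constant abelian variety over a complex function field of genus $q\ge 2$ has level $O(q)$, with a constant independent of the dimension. The main tool is a plurisubharmonic function on Siegel space built from the Harder–Narasimhan filtration of the period lattice.

## 1. Introduction

Let $\mathcal A_g(n)=\Gamma(n)\backslash\mathbb H_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g$ with full level $n$ structure. Let $\mathcal A_g(n)^*$ be its Satake compactification. The modular curve $X(n)=\mathcal A_1(n)^*$ is hyperbolic exactly when $n\ge7$. We determine the corresponding threshold for every $g$.

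**Previous results.**

- Nadel [Na] proved that for $n\ge\max(28,\,g(g+1)/2)$, a non-constant principally polarized abelian variety over a function field of genus at most one has no level $n$ structure.
- Rousseau [Ro] improved this to $n>6g$, and proved Kobayashi hyperbolicity modulo the boundary in that range.
- Following work of Abramovich and Várilly-Alvarado [AV], Brunebarbe proved that all subvarieties of $\mathcal A_g(n)$ are of general type for $n>12g$ [B1], and then for $n>6g$ [B2, Theorem 7.1]. See also Cadorel [Ca].
- Over curves of higher genus, Noguchi [No] and Hwang–To [HT] obtained bounds on the level, and Brunebarbe [B2] gave the bound $n\le 6g\cdot\mathrm{gonality}$. Looper–Yap [LY] bounded all rational torsion of traceless abelian varieties in terms of $g$ and the gonality, and Gao–Gu [GG] gave explicit bounds.

All these bounds depend on $g$. The following ones do not.

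**Theorem A.** *For all $g,n\ge1$ the following are equivalent.*

1. *$n\ge7$.*
2. *$\mathcal A_g(n)^*$ is Kobayashi hyperbolic.*
3. *Every positive-dimensional irreducible subvariety of $\mathcal A_g(n)^*$ is of general type.*
4. *If $K$ is the function field of a complex curve of genus at most one, every $g$-dimensional abelian variety $A/K$ with $A[n]\subset A(K)$ is constant.*

By the Torelli theorem, all subvarieties of the moduli space of curves $\mathcal M_g(n)$ are therefore of general type for $n\ge7$. Under Lang's conjecture, $\mathcal A_g(n)$ has finitely many points over every number field as soon as $n\ge 7$.

**Theorem B.** *There is an absolute constant $C_0$ with the following property. Let $K$ be the function field of a complex curve of genus $q\ge2$. If $A/K$ is a non-constant abelian variety of any dimension with $A[n]\subset A(K)$, then $n\le C_0q$.*

We also prove two inequalities of independent interest. Let $X$ be a smooth complex projective variety and $D=\sum D_i$ a simple normal crossing divisor. Consider a principally polarized abelian scheme of relative dimension $g$ over $X\setminus D$ with unipotent local monodromies. Let $\lambda$ be its extended Hodge line bundle. Let $r_i$ be the toric rank along $D_i$, and $c_i$ the number of geometric components of the Néron fibre there. We put $r_ic_i^{1/r_i}=0$ if $r_i=0$.

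**Theorem C.**

1. *The class $4\pi\lambda-\sum r_ic_i^{1/r_i}D_i$ is pseudo-effective.*
2. *If $X$ is not uniruled, the class $gK_X+\sum r_iD_i-2\lambda$ is pseudo-effective.*

For $g=1$ one has $12\lambda=\sum c_iD_i$, so $4\pi$ cannot be lowered below $12$. A level $n$ structure forces $c_i^{1/r_i}\ge n$. The ranks $r_i$ then cancel between the two inequalities, leaving the condition $n>2\pi$.

**Method and credit.** Following Green, Griffiths and Robles [GGR], we compare the log canonical bundle with the Hodge bundle through the logarithmic Higgs field. They also correct the Hodge bundle by a boundary divisor $\sum a_iD_i$ whose weights depend on the component, drawing the necessary positivity from the extension data of the limit mixed Hodge structures. Theorem C(1) gives a similar correction in weight one with explicit universal weights. The extension data appear in the Schur complements of §3.

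On Hilbert modular varieties, where cusp neighbourhoods are disjoint, related cusp potentials were used by Bakker and Tsimerman [BT]. On Siegel space the cusp neighbourhoods overlap. Our main new point is that the Stuhler–Grayson filtration glues the cusp potentials with no loss.

De Jong and Shokrieh [dJS] bound the Faltings height from below by tropical second moments, a bound also found by Wagener. Comparing a Voronoi cell with a ball shows that such a moment is at least $rc^{1/r}/(2\pi e)$. That constant would not reach $n=7,8$. For curves, Theorem C(2) is a form of the Arakelov inequality [Fa]. In higher dimension, Brunebarbe [B2] proved the inequality with $g$ in place of each $r_i$.

## 2. Standard facts

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and abbreviate plurisubharmonic to psh. On a Riemann surface with conformal metric $\rho^2|dz|^2$, area form $d\sigma$ and Laplacian $\Delta$, we have $dd^cu=\frac1{4\pi}\Delta u\,d\sigma$.

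### 2.1. Siegel space

For $\tau\in\mathbb H_g$ put $Y=\operatorname{Im}\tau$. Let $Y_{>k}$ be the lower right block of size $g-k$, with $\det Y_{>g}=1$.

The Hodge bundle $E$ of $\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$ has the frame $dw_1,\dots,dw_g$, whose Gram matrix is $Y$ up to a constant. Thus $\lambda=\det E$ has curvature $\omega=-dd^c\log\det Y$. The Higgs field is $\theta=d\tau:E\to E^\vee\otimes\Omega^1$.

Along a holomorphic curve $\tau(z)$, let $s_1\ge\dots\ge s_g$ be the singular values of $\rho^{-1}Y^{-1/2}\tau'Y^{-1/2}$. They are $\mathrm{Sp}_{2g}(\mathbb R)$-invariant, and direct differentiation gives
$$-\Delta\log\det Y=\sum_j s_j^2. \tag{2.1}$$
Replacing $\tau$ by a principal submatrix restricts the bilinear form $\tau'$ to a subspace of $(\mathbb C^g,Y)$. It therefore does not increase any $s_j$. We call this *compression*.

### 2.2. Degenerations

Consider a family over a polydisc minus $\{z=0\}$ with unipotent monodromy. By the nilpotent orbit theorem [Sc], in a suitable integral symplectic basis
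$$\tau=\frac{\log z}{2\pi i}\begin{pmatrix}B&0\\0&0\end{pmatrix}+\tau_0. \tag{2.2}$$
Here $B$ is a positive definite integral $r\times r$ matrix, $\tau_0$ is holomorphic on the polydisc, and $(\operatorname{Im}\tau_0)_{>r}>0$.

The integer $r$ is the toric rank, and $c=\det B$ is the number of Néron components [FC]. The $dw_j$ frame the canonical extension of $E$, so $\theta$ has a logarithmic pole with residue of rank $r$. Put $\ell=\frac1{2\pi}\log(1/|z|)$. Near $z=0$ we have $Y=O(\ell)$ and $Y^{-1}=O(1)$.

Suppose that a family has a level $n\ge3$ structure. Its local monodromy is quasi-unipotent and congruent to $1$ modulo $n$, hence unipotent. Moreover $B\equiv0\pmod n$, so
$$c^{1/r}\ge n\qquad\text{if }r>0. \tag{2.3}$$

A psh function $u$ on $\{z\ne0\}$ with $u\le O(\log\ell)$ extends as a psh function across $z=0$. Indeed, the maximum principle applied to $u+\varepsilon\log|z|$ shows that $u$ is locally bounded above. Psh functions also extend across analytic sets of codimension at least two.

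### 2.3. Euclidean lattices

For a Euclidean lattice $M$ of rank $r>0$, put $y(M)=\operatorname{covol}(M)^{-2/r}$. Call $M$ *semistable* if $y(M')\le y(M)$ for all nonzero sublattices $M'$.

By Stuhler and Grayson [St, Gr], $M$ has a unique filtration by saturated sublattices whose successive quotients, with their quotient metrics, are semistable with strictly decreasing $y$. List these values, with the ranks as multiplicities, as $y_1(M)\ge\dots\ge y_r(M)$. Their product is $\operatorname{covol}(M)^{-2}$. We use two standard properties of this *canonical filtration*.

- If $M'\subset M$, then $y_i(M')\le y_i(M)$ for $i\le\operatorname{rk}M'$.
- The canonical filtration of $M^\vee$ consists of the annihilators of the steps for $M$, and the values $y_i$ are inverted.

Let $\Lambda_\tau$ be $\mathbb Z^{2g}$ with its standard symplectic form $Q$ and the norm
$$\|(a,b)\|^2=(a+\bar\tau b)^{t}\,Y^{-1}(a+\tau b).$$
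The form $Q$ identifies $\Lambda_\tau$ isometrically with its dual. Hence the numbers $y_i=y_i(\Lambda_\tau)$ satisfy $y_1\ge\dots\ge y_g\ge1$.

If $W$ is the step collecting the values $y>1$, then $W^\perp$ is the step collecting the values $y\ge1$. In particular **$W$ is isotropic**. Let $\mathbb F(\tau)$ be the isotropic flag formed by the steps contained in $W$.

## 3. The potential

Let $\varphi:(0,\infty)\to\mathbb R$ be smooth, increasing and concave, with $\varphi(1)=0$ and $\varphi'(1)=1$. Define
$$\Phi_\varphi(\tau)=\sum_{i=1}^g\bigl(\varphi(y_i)-\log y_i\bigr),\qquad \Psi_\varphi=-\log\det Y-\Phi_\varphi .$$
The function $\Phi_\varphi$ is invariant under $\mathrm{Sp}_{2g}(\mathbb Z)$.

**Proposition 3.1.** *The function $\Psi_\varphi$ is continuous and psh on $\mathbb H_g$. Along any holomorphic curve the following also hold.*

*(i) Let $T>1$ and $a>0$, and suppose that $y\varphi'(y)\ge a$ and $-y^2\varphi''(y)\ge a$ for all $y\ge T$. Put $\nu=\#\{i\le g:y_i<T\}$. Then, as distributions,*
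$$\Delta\Psi_\varphi\ge a\sum_{j>\nu}s_j^2 .$$

*(ii) The map $(\log y_1,\dots,\log y_g)$ to Euclidean $\mathbb R^g$ is $1$-Lipschitz along paths for the Hodge length element $(\sum s_j^2)^{1/2}\rho|dz|$.*

*Proof.* **Step 1: a fixed flag.** Let $\mathbb F=(0=W_0\subset\dots\subset W_m)$ be a flag of saturated isotropic sublattices. Put
$$k_j=\operatorname{rk}W_j,\qquad d_j=k_j-k_{j-1},\qquad \eta_j(\tau)=y(W_j/W_{j-1}).$$
Define the smooth function
$$G_{\mathbb F}=\sum_j d_j\bigl(\varphi(\eta_j)-\log\eta_j\bigr).$$

After an integral symplectic change of basis, $W_j$ is spanned by the first $k_j$ vectors $(e_i,0)$. Its Gram matrix is then the upper left block of $Y^{-1}$, which has determinant $\det Y_{>k_j}/\det Y$. Therefore
$$\eta_j^{d_j}=\frac{\det Y_{>k_{j-1}}}{\det Y_{>k_j}}=\det S_j, \tag{3.1}$$
where $S_j$ is the Schur complement, defined by
$$x^tS_jx=\min_u\,(x,u)^t\,Y_{>k_{j-1}}(x,u).$$

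This formula shows that $S_j$ is a concave matrix-valued function of $Y$. The function $\det^{1/d_j}$ is concave and increasing on positive matrices. So $\eta_j$ is concave in $Y$, and so is $\varphi(\eta_j)$. Both are therefore plurisuperharmonic in $\tau$. The logarithms telescope by (3.1), giving
$$\omega-dd^cG_{\mathbb F}=-\sum_jd_j\,dd^c\varphi(\eta_j)-dd^c\log\det Y_{>k_m}. \tag{3.2}$$
Every term on the right, taken with its sign, is nonnegative.

**Step 2: agreement to first order.** Let $Z_{\mathbb F}$ be the closure of $\{\tau:\mathbb F(\tau)=\mathbb F\}$. Each nonzero member of $\mathbb F(\tau)$ has covolume less than $1$. Only finitely many such sublattices occur as $\tau$ ranges over a compact set. So the $Z_{\mathbb F}$ form a locally finite closed cover of $\mathbb H_g$.

Let $\tau\in Z_{\mathbb F}$. Passing to the limit in the defining inequalities, we find that:

- the quotients $W_j/W_{j-1}$ are semistable at $\tau$;
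- $\eta_1\ge\dots\ge\eta_m\ge1$;
- all nonzero sublattices of $\Lambda_\tau/W_m$ have $y\le1$.

By uniqueness, $\mathbb F(\tau)$ is obtained from $\mathbb F$ by merging consecutive blocks with equal $\eta_j$ and discarding blocks with $\eta_j=1$. Now
$$dG_{\mathbb F}=\sum_j\bigl(\eta_j\varphi'(\eta_j)-1\bigr)\,d\log\eta_j^{d_j}.$$
The functions $\log\eta_j^{d_j}$ add when blocks are merged. A block with $\eta_j=1$ contributes nothing to $G_{\mathbb F}$ or to $dG_{\mathbb F}$. Hence $G_{\mathbb F}$ and $G_{\mathbb F(\tau)}$ have the same value and the same differential at $\tau$.

Thus $\Phi_\varphi=G_{\mathbb F}$ on $Z_{\mathbb F}$, and there is a well-defined $1$-form $\xi$ equal to $dG_{\mathbb F}$ on $Z_{\mathbb F}$.

**Step 3: gluing.** Suppose that a function $u$ on a manifold agrees with a smooth function $u_\alpha$ on each member $Z_\alpha$ of a locally finite closed cover. Every point sufficiently close to $x$ lies in some $Z_\alpha$ containing $x$. So $u$ is continuous, and its pointwise Lipschitz constant at $x$ is at most $\max_{Z_\alpha\ni x}|du_\alpha(x)|$. Hence $u$ is locally Lipschitz. A Lipschitz function has zero derivative almost everywhere on its zero set, so $du=du_\alpha$ almost everywhere on $Z_\alpha$.

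This gives continuity of $\Phi_\varphi$. Now apply it on a holomorphic curve, first to $\Phi_\varphi$ and then to the coefficients of $\xi$. We find that $d\Phi_\varphi=\xi$ is locally Lipschitz. The distribution $\Delta\Phi_\varphi$ is therefore a locally bounded function, equal to $\Delta G_{\mathbb F}$ almost everywhere on the preimage of $Z_{\mathbb F}$. By (3.2), $\Psi_\varphi$ is subharmonic on every holomorphic curve, so it is psh.

**Step 4: proof of (i).** Take $\mathbb F=\mathbb F(\tau)$ at the point considered. Since $-\Delta\eta_j\ge0$, a block with $\eta_j\ge T$ satisfies
$$-\Delta\varphi(\eta_j)=-\varphi'(\eta_j)\Delta\eta_j-\varphi''(\eta_j)|\nabla\eta_j|^2\ \ge\ -a\,\Delta\log\eta_j .$$
These blocks have total rank $g-\nu$. Discarding the other terms of (3.2) gives, almost everywhere,
$$\Delta\Psi_\varphi\ge -a\,\Delta\bigl(\log\det Y-\log\det Y_{>g-\nu}\bigr)\ge a\sum_{j>\nu}s_j^2 .$$
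The last inequality follows from (2.1) and compression.

**Step 5: proof of (ii).** On $Z_{\mathbb F}$, the vector $(\log y_i)_{i\le g}$ consists of the $\log\eta_j$ with multiplicities $d_j$, followed by zeros. At a given point, choose a $Y$-orthonormal basis of $\mathbb R^g$ adapted to the subspaces defining the $Y_{>k_j}$. By (3.1), $d_j\,d\log\eta_j$ is the trace of the $j$-th diagonal block of $dY$ in this basis. By Cauchy–Schwarz,
$$\sum_j d_j(d\log\eta_j)^2\le\|dY\|^2\le\|d\tau\|^2=\sum_js_j^2\,\rho^2|dz|^2 .$$
The pointwise Lipschitz bound of Step 3 finishes the proof. ∎

From now on, $\Phi$ and $\Psi$ without a subscript refer to $\varphi(y)=y-1$. Thus
$$\Phi=\sum_{i\le g}f(y_i)\ge0,\qquad f(y)=y-1-\log y,\qquad dd^c\Phi\le\omega .$$

## 4. Proof of Theorem C(1)

Consider a degeneration (2.2) with $r>0$, and let $W$ be spanned by the first $r$ basis vectors. Then
$$y_1\cdots y_r\ge\operatorname{covol}(W)^{-2}=\frac{\det Y}{\det Y_{>r}}=\det\bigl(\ell B+O(1)\bigr).$$
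The function $t\mapsto f(e^t)$ is convex and increasing for $t\ge0$. Hence
$$\Phi\ge r\,f\bigl((y_1\cdots y_r)^{1/r}\bigr)\ge r\,c^{1/r}\ell-O(\log\ell). \tag{4.1}$$

Multiply the squared Hodge norm on $\lambda|_{X\setminus D}$ by $e^\Phi$. This is well defined because $\Phi$ is invariant. The new metric has the psh local weights $\Psi$.

Put $a_i=r_ic_i^{1/r_i}/4\pi$. Near a smooth point of $D$ lying on $D_i=\{z=0\}$, (4.1) gives
$$\Psi-a_i\log|z|^2\le O(\log\ell).$$
If $r_i=0$, the same bound follows from $\Phi\ge0$. These functions therefore extend as psh functions across the smooth locus of $D$, and the resulting metric extends across the singular locus. So $\lambda-\sum a_iD_i$ is represented by a closed positive current. ∎

## 5. Hyperbolicity

**Lemma 5.1.** *Let $\tau(z)$ be a holomorphic curve, and let the conformal metric have constant curvature $\kappa$. If $s_k(z_0)>0$, there is a smooth function $v\le\log(s_1\cdots s_k)^2$ near $z_0$, with equality at $z_0$, such that*
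$$\Delta v(z_0)=2\sum_{j\le k}\bigl(s_j(z_0)^2+\kappa\bigr).$$

*Proof.* Using $\mathrm{Sp}_{2g}(\mathbb R)$ and Takagi's factorization, assume that $\tau(z_0)=iI$ and that $\tau'(z_0)$ is diagonal with decreasing nonnegative entries. Let $\tau_k$ be the upper left $k\times k$ block, and put
$$v=\log|\det\tau_k'|^2-2\log\det\operatorname{Im}\tau_k-k\log\rho^2 .$$
The inequality follows from compression. The Laplacian follows from (2.1) applied to $\tau_k$, together with $-\Delta\log\rho^2=2\kappa$. ∎

We use this with the standard barrier principle. Let $u$ and $w$ be continuous. If at each point $u$ is touched from below by a smooth function whose Laplacian there is at least $w$, then $\Delta u\ge w$ as distributions.

**Proof of (1)⇒(2) in Theorem A.** By Brody's theorem for compact complex spaces [Ko], it suffices to exclude a non-constant holomorphic map $\mathbb C\to\mathcal A_g(n)^*$.

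The target is stratified by finitely many copies of $\mathcal A_{g'}(n)$ with $g'\le g$ [FC, Ch. V]. The Zariski closure of the image is irreducible, so one stratum contains a dense open subset of it. The set $S\subset\mathbb C$ of points not mapped to this stratum is closed and discrete. At each point of $S$ we have (2.2) with $r\ge1$, since for $r=0$ the map would extend into the stratum.

Use the Euclidean metric on $\mathbb C$. Let $k\ge1$ be the maximal rank of $\tau'$, and put $P=s_1\cdots s_k$. Since $n\ge7>2\pi$, we may choose $\beta$ with $4\pi/n<\beta<2$. Define
$$u=\frac1k\bigl(\log P^2-\beta\Phi\bigr).$$
On $\{P>0\}$, Lemma 5.1 gives $\Delta\log P^2\ge2\sum s_j^2$, and Proposition 3.1 gives $\Delta\Phi\le\sum s_j^2$. By the inequality of arithmetic and geometric means and by $\Phi\ge0$,
$$\Delta u\ge\frac{2-\beta}{k}\sum_{j\le k}s_j^2\ge(2-\beta)P^{2/k}\ge(2-\beta)e^u .$$

Near a point of $S$, the minors of $\tau'$ have poles of order at most $r$, and $Y^{-1}$ is bounded. So $P=O(|z|^{-r})$. By (2.3) and (4.1),
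$$e^{ku}\le|z|^{\,r(\beta n/2\pi-2)}\,\ell^{O(1)}\longrightarrow0 .$$
Thus $e^u$ extends continuously to $\mathbb C$ and vanishes on $S$.

We finish with Ahlfors's argument. On $|z|<R$, the function
$$u_R=\log\frac{8R^2}{(2-\beta)(R^2-|z|^2)^2}$$
satisfies $\Delta u_R=(2-\beta)e^{u_R}$. The open set $\{u>u_R\}$ is relatively compact in $\{|z|<R,\ e^u>0\}$. On it, $u-u_R$ is subharmonic with zero boundary values, so the set is empty. Letting $R\to\infty$ gives $P\equiv0$, a contradiction. ∎

## 6. General type

### 6.1. Slopes

We use the following published results on a smooth projective variety $X$.

- [BDPP] A divisor class is pseudo-effective if and only if it is nonnegative on all movable curve classes. If $X$ is not uniruled, $K_X$ is pseudo-effective.
- [GKP] For slopes with respect to a movable class, torsion-free sheaves have Harder–Narasimhan filtrations, and $\mu_{\max}$ is additive under tensor products modulo torsion.
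- [CP] If $K_X$ is pseudo-effective, every torsion-free quotient of $\Omega^1_X$ has pseudo-effective determinant.

In the setting of Theorem C(2), fix a movable class $\alpha$ and write $\deg\mathcal F=c_1(\mathcal F)\cdot\alpha$. Put $\delta=K_X\cdot\alpha$. The results above give $\delta\ge0$ and $\mu_{\max}(\Omega_X^1)\le\delta$.

A *subpair* of $(E,E^\vee)$ consists of saturated subsheaves $\mathcal F\subset E$ and $\mathcal G\subset E^\vee$ with $\theta(\mathcal F)\subset\mathcal G\otimes\Omega^1_X(\log D)$. Every subpair satisfies
$$\deg\mathcal F+\deg\mathcal G\le0. \tag{6.1}$$

This is the usual semistability of a Hodge bundle, and we recall the proof. By Griffiths's curvature formula [Gf], the curvature of $\det\mathcal F\otimes\det\mathcal G$ in a direction $\zeta$ is at most a positive multiple of
$$\|\theta_\zeta|_{\mathcal F}\|^2-\|\theta_\zeta^*|_{\mathcal G}\|^2 .$$
This is nonpositive because $\theta_\zeta\mathcal F\subset\mathcal G$. So the logarithm of the Hodge norm of a local generator is psh off $D$. It is at most $O(\log\ell)$ near $D$, hence extends. The dual line bundle is thus pseudo-effective, which gives (6.1).

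For a nonzero pair of ranks $(a,b)$, put $w=(a-b)/(a+b)$. Call the pair *generically semistable* if no subpair over $\mathbb C(X)$ has larger $w$. When $a,b>0$, this says that all subpairs of ranks $(a',b')$ satisfy $a'/a\le b'/b$.

**Lemma 6.1.** *Let $\theta:\mathcal F\to\mathcal G\otimes\Omega^1_X(\log D)$ be a generically semistable pair of torsion-free sheaves, of ranks $a,b$ and degrees $e,e'$. Let $t_i$ be the generic rank of its residue along $D_i$, and put $R=\sum t_iD_i\cdot\alpha$. Then*
$$e-e'\le w\,(e+e')+R+\tfrac12(a+b)\delta .$$

*Proof.* We have
$$e-e'-w(e+e')=\frac{2(be-ae')}{a+b}. \tag{6.2}$$
This vanishes if $ab=0$, so assume $a,b>0$.

First suppose that $\theta$ has no poles. Write $\mathcal F^{>t}$ for the part of the Harder–Narasimhan filtration with slopes greater than $t$. The map
$$\mathcal F^{>t}\to(\mathcal G/\mathcal G^{>t-\delta})\otimes\Omega^1_X$$
vanishes, since the target has $\mu_{\max}\le t$. Generic semistability gives $\operatorname{rk}\mathcal F^{>t}/a\le\operatorname{rk}\mathcal G^{>t-\delta}/b$. Integrating in $t$ yields $e/a\le e'/b+\delta$.

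In general we can remove the poles in two ways, without changing the generic fibre. We can replace $\mathcal F$ by $\theta^{-1}(\mathcal G\otimes\Omega^1_X)$, which has degree $e-R$. Or we can replace $\mathcal G$ by $\mathcal G+\theta(\mathcal F\otimes T_X)\subset\mathcal G(D)$, which has degree $e'+R$. These give, respectively,
$$be-ae'\le bR+ab\,\delta,\qquad be-ae'\le aR+ab\,\delta .$$
Add them, and use (6.2) and $2ab/(a+b)\le(a+b)/2$. ∎

### 6.2. Proof of Theorem C(2)

Take the Harder–Narasimhan filtration of the pair $(E,E^\vee)$ over $\mathbb C(X)$ for the slope $w$. It is obtained by choosing the largest subpair of maximal $w$ and repeating in the quotient. After saturation we get subpairs $(\mathcal F_j,\mathcal G_j)$ for $0\le j\le m$. Their successive quotients are generically semistable, with $w_1>\dots>w_m$.

Put $\Sigma_j=\deg\mathcal F_j+\deg\mathcal G_j$. Then $\Sigma_j\le0$ by (6.1), and $\Sigma_0=\Sigma_m=0$. Hence
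$$\sum_jw_j(\Sigma_j-\Sigma_{j-1})=\sum_{j<m}(w_j-w_{j+1})\Sigma_j\le0 .$$

At the generic point of $D_i$ the filtration is by subbundles, and the residue of $\theta$ is block triangular. The ranks of its diagonal blocks therefore add up to at most $r_i$. Summing Lemma 6.1 over the quotients gives
$$2\lambda\cdot\alpha\le\sum_ir_iD_i\cdot\alpha+g\,K_X\cdot\alpha .$$
This holds for every movable $\alpha$. ∎

### 6.3. End of the proof of Theorem A

**(1)⇒(3).** Let $V\subset\mathcal A_g(n)^*$ be irreducible of positive dimension. A dense open subset of $V$ lies in a stratum $\mathcal A_{g'}(n)$. Choose a log smooth projective model $(X,D)$ of its smooth locus, and pull back the universal family.

The period map is generically immersive, so $\lambda$ is big [GGR, §3.1]. By §5, $V$ contains no rational curve, so $X$ is not uniruled. Theorem C and (2.3) show that
$$g'K_X-\Bigl(2-\frac{4\pi}{n}\Bigr)\lambda$$
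is pseudo-effective. Since $n>2\pi$, $K_X$ is big.

**(1)⇒(4).** If $A[n]\subset A(K)$, the same holds for $A^\vee$ by the Weil pairing. By Zarhin's trick [Za], $(A\times A^\vee)^4$ is principally polarized. It defines a map from a curve of genus at most one to $\mathcal A_{8g}(n)^*$, which is constant by §5. The moduli space is fine, so $(A\times A^\vee)^4$ is constant. An abelian subvariety of a constant abelian variety is constant, so $A$ is constant.

**The converses.** For $n\le6$ the curve $X(n)$ has genus at most one. Taking $g$-th powers of elliptic curves gives a non-constant map $X(n)\to\mathcal A_g(n)^*$, so (2) and (3) fail. The $g$-th power of the universal elliptic curve, or of the Legendre curve if $n\le2$, contradicts (4). ∎

## 7. Proof of Theorem B

Proposition 3.1(i) shows that directions lying deep in a cusp carry little Hodge area. We will use an isogeny to push almost all directions deep into a cusp over a sizeable piece of the curve.

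We may assume $n\ge3$. As in §6.3, we may also assume that $A$ is principally polarized. Let $C$ be the compact curve of genus $q$ with its hyperbolic metric, and let $S\subset C$ be the set of bad reduction. Put $h=\deg\lambda$.

The Hodge weight $-\log\det Y$ is $O(\log\ell)$ at $S$, so its curvature has no atoms. Together with Theorem C(1), this gives
$$\int_C\sum_js_j^2\,d\sigma=4\pi h>0,\qquad \sum_{x\in S}r_x\le\frac{4\pi h}{n}. \tag{7.1}$$
Below, $\lesssim$ and $\gtrsim$ denote inequalities up to absolute constants.

**Step 1: large singular values carry little area.** We claim that
$$\int_C\sum_j(s_j^2-1)_+\,d\sigma\le\frac{8\pi^2h}{n}. \tag{7.2}$$
Let
$$u=\sum_j\log^+s_j^2=\max_{0\le k\le g}\log(s_1\cdots s_k)^2 .$$
At each point apply Lemma 5.1 with $\kappa=-1$ and $k=\#\{j:s_j>1\}$, taking $v=0$ if $k=0$. This gives $\Delta u\ge2\sum(s_j^2-1)_+$ on $C\setminus S$.

Near $x\in S$, the subharmonic function $u+r_x\log|z|^2$ is bounded above, so it extends. Hence on $C$,
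$$\Delta u\ge2\sum_j(s_j^2-1)_+-4\pi\sum_{x\in S}r_x\delta_x,$$
where $\delta_x$ is the Dirac mass. Integrating and using (7.1) proves (7.2).

**Step 2: an isogeny into the cusp.** For every $x_0\in C\setminus S$ there is a principally polarized family $A'$ over $C\setminus S$, isogenous to the product of $A$ and a constant abelian variety, such that
$$y_i(A'_{x_0})\ge n/2\qquad\text{for all }i\le\dim A'. \tag{7.3}$$

To construct it, let $\Lambda$ be the period lattice at $x_0$, and let $W$ be the step collecting the values $y>1$. Then $M=W^\perp/W$ is zero or semistable with $y=1$. In the coordinates of §3, it is the period lattice of the block $\tau_{>\operatorname{rk}W}$. Let $\overline M$ be the period lattice of the complex conjugate abelian variety. It has the same norm and the opposite symplectic form.

Give $\Lambda_1=\Lambda\oplus\overline M$ the product form $Q_1$. The sublattice
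$$L=\{(v,\ v\bmod W):v\in W^\perp\}$$
is saturated and Lagrangian. It contains $W$, and $L/W$ is $M$ with its squared norm doubled. So $y_i(L)\ge1/2$ for all $i$.

Put $\Lambda_2=\Lambda_1+\frac1nL$. Extending a basis of $L$ to a symplectic basis shows that $nQ_1$ is integral and unimodular on $\Lambda_2$. The monodromy, acting trivially on $\overline M$, is congruent to $1$ modulo $n$, so it preserves $\Lambda_2$. Thus $(\Lambda_2,nQ_1)$ defines a principally polarized family $A'$.

Its squared norm is $n$ times the old one. So the sublattice $\frac1nL$, which has rank $\dim A'$, has all $y_i\ge n/2$. This proves (7.3).

The family $A'$ has unipotent local monodromies. It has the same nonzero $s_j$ as $A$, and hence the same $h$.

**Step 3: deep directions carry little area.** For $T>1$ put
$$\nu(x)=\#\{i\le\dim A':y_i(A'_x)<T\}.$$
Apply Proposition 3.1(i) to $A'$ with
$$\varphi(y)=(T+1)\log\frac{y+T}{1+T},\qquad a=\frac T4 .$$
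Since $\varphi(y)\ge\log y$ for $y\ge1$, we have $\Phi_\varphi\ge0$. So the weights $\Psi_\varphi$ extend across $S$ and define a semipositive metric on a line bundle of degree $h$. Therefore
$$\int_C\sum_{j>\nu(x)}s_j^2\,d\sigma\le\frac{16\pi h}{T}. \tag{7.4}$$

**Step 4: the choice of $x_0$.** Call an open subset of $C$ a *box* if it is diffeomorphic to $\{0<t<1,\ 1<v<H\}$ for some $H\ge2$, with its metric comparable to $(dt^2+dv^2)/v^2$ up to an absolute constant.

Up to a null set, $C$ is covered by $O(q)$ boxes. To see this, use the collar theorem [Bu, §4.1]. There are at most $3q-3$ simple closed geodesics of length $l\le2\operatorname{arcsinh}1$. Their collars have the metric $dp^2+l^2\cosh^2p\,dt^2$, where $t\in\mathbb R/\mathbb Z$, $|p|<p_0$ and $\sinh p_0\sinh(l/2)=1$. Each half-collar, cut along $t=0$, is a box with $v=e^{p_0-|p|}$. Outside the collars the injectivity radius is at least $\operatorname{arcsinh}1$. By area, that part is covered by $O(q)$ embedded squares of a fixed size, and these are boxes with $H=2$.

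By (7.1), some box $U$ satisfies
$$m:=\int_U\sum_js_j^2\,d\sigma\gtrsim h/q. \tag{7.5}$$

Put $e(t,v)=v^{-1}(\sum s_j^2)^{1/2}$, so that $\iint e^2\,dt\,dv\lesssim m$. Choose $v_0\in(1,2)$ such that the line $v=v_0$ misses $S$ and $\int_0^1e(t,v_0)^2dt\lesssim m$. Let $x_0=(\frac12,v_0)$.

Join $x_0$ to $x=(t,v)$ by a horizontal segment followed by a vertical one. For almost all $x$ this path misses $S$, and its Hodge length $d(x)$ satisfies
$$d(x)\lesssim\sqrt m+\int_1^2e(t,v')\,dv'+\int_1^ve(t,v')\,dv' .$$
Hardy's inequality states that $\int_1^H(\int_1^ve)^2\,v^{-2}dv\le4\int_1^He^2$. It follows that
$$\int_Ud(x)^2\,d\sigma\le C_1m \tag{7.6}$$
for an absolute constant $C_1>0$.

**Step 5: conclusion.** Take the family $A'$ attached to this $x_0$, and put $T=\frac n2e^{-\sqrt{2C_1}}$. If $T\le1$, then $n$ is bounded by an absolute constant. So assume $T>1$.

By (7.3), each index counted by $\nu(x)$ has had $\log y_i$ decrease by at least $\sqrt{2C_1}$ between $x_0$ and $x$. Proposition 3.1(ii) gives $2C_1\nu(x)\le d(x)^2$. By (7.6), $\int_U\nu\,d\sigma\le m/2$.

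At every point,
$$\sum_js_j^2\le\nu+\sum_j(s_j^2-1)_++\sum_{j>\nu}s_j^2 .$$
Integrate over $U$ and use (7.2) and (7.4):
$$m\le\frac m2+\frac{8\pi^2h}{n}+\frac{16\pi h}{T}.$$
Thus $m\lesssim h/n$. Since $h>0$, comparison with (7.5) gives $n\lesssim q$. ∎

**Remark.** Theorem B is in terms of the genus, and we do not prove a dimension-free bound in terms of the gonality. Theorem A also leaves open whether $\mathcal A_g(6)^*$, which contains elliptic curves, contains a rational curve for some $g$.
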